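\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\inn}{\text{ in }}
\newcommand{\err}{O(R^{-\infty})}
\newcommand{\capa}{\mathrm{Cap}^{\mathrm{hom}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Bad}{Bad}
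\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Two}{Two}

\begin{document}

\title[Sharpness and disconnection with random conductances]{Sharpness and exact disconnection asymptotics for the harmonic crystal with random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the level-sets of the Gaussian free field on $\Z^d$, $d\ge3$, with uniformly elliptic random conductances. Chiarini and Nitzschner bounded the quenched probability of disconnecting a macroscopic body from above and from below, in terms of two critical levels whose equality they left open. We prove that both levels equal the percolation threshold when the conductances are i.i.d., and more generally when they form a block factor of i.i.d.\ variables with the symmetries of the lattice. This gives the exact rate of disconnection, and the entropic push-down of the conditioned field, in the whole supercritical phase. We also show that ergodicity is not enough: for a suitable symmetric factor of i.i.d.\ variables, the two levels differ and the rate of disconnection does not exist.
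\end{abstract}

\maketitle

\section{Introduction}

This article concerns the sharpness of the percolation transition for the level-sets of a disordered harmonic crystal, and its consequences for large deviations. For the homogeneous Gaussian free field on $\Z^d$, $d\ge 3$, the existence of the transition goes back to~\cite{BLM,RS}. The cost of disconnecting a macroscopic body, and the effect of this event on the field, were estimated in~\cite{Szn,Nit,CN20} in terms of two auxiliary critical levels. Duminil-Copin, Goswami, Rodriguez and Severo~\cite{DGRS} proved that these levels agree, so that the estimates match. Chiarini and Nitzschner~\cite{CN} extended the estimates to stationary, ergodic, uniformly elliptic conductances, and put forward the equality of the corresponding levels as plausible but open. We show that this equality holds for i.i.d.\ conductances, and that it is false in the ergodic class.

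Later work on the disordered field has treated hard wall repulsion~\cite{CP} and the existence of a transition on supercritical Bernoulli clusters~\cite{CLN}. Subcritical sharpness is known for a large class of stationary Gaussian fields~\cite{Mui}. As recorded in~\cite{CMN}, full sharpness for strongly correlated Gaussian fields has so far been established only for the homogeneous free field and for certain planar fields. To our knowledge, neither half of sharpness was known for non-constant i.i.d.\ conductances.
\medskip

We now give precise statements. Fix $d\ge3$ and $\lambda\in(0,1)$, and let $\EE_d$ be the set of nearest-neighbor edges of $\Z^d$. For $\omega\in[\lambda,1]^{\EE_d}$, put $\mathcal L^\omega h(x)=\sum_{y\sim x}\omega_{\{x,y\}}(h(y)-h(x))$, and let $g^\omega$ be the Green function of $-\mathcal L^\omega$. Under $\PP^\omega$, the field $\varphi$ is centered Gaussian with covariance $g^\omega$, and $E^{\ge\alpha}=\{x:\varphi_x\ge\alpha\}$. The conductances are sampled from a stationary ergodic law $P$. We write $|\cdot|$ for the sup-norm, $B(x,r)$ for its closed balls in $\Z^d$, $B_r=B(0,r)$, and $\partial$ for the external boundary.

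Three critical levels are attached to this model in~\cite{CN}. The first, $\alpha_*$, is the threshold for the existence of an infinite component of $E^{\ge\alpha}$. The second, $\alpha_{**}$, is the infimum of those $\alpha$ for which, for some $\rho>1$,
\[
\lim_{L\to\infty}\ \sup_{x\in B_{L^\rho}}\PP^\omega\big[B(x,L)\lr\partial B(x,2L)\inn E^{\ge\alpha}\big]=0 .
\]
For $\beta_-<\beta_+$, let $\Bad_L(\beta_+,\beta_-)$ be the event that one of the following happens:
\begin{itemize}
\item $[0,L)^d\cap E^{\ge\beta_+}$ has no component of diameter at least $L/10$;
\item for some unit vector $e\in\Z^d$, a component of $[0,L)^d\cap E^{\ge\beta_+}$ and a component of $(Le+[0,L)^d)\cap E^{\ge\beta_+}$, both of diameter at least $L/10$, are not connected in $[-3L,4L)^d\cap E^{\ge\beta_-}$.
\end{itemize}
The third level, $\overline\alpha$, is the supremum of those $\alpha$ such that for all $\beta_-<\beta_+<\alpha$ there is $\rho>d-1$ for which the $\PP^\omega$-probabilities of the translates of $\Bad_L(\beta_+,\beta_-)$ by $x\in B_{L^\rho}$ decay faster than any power of $L$, uniformly in $x$. By~\cite[Section 3]{CN}, the three levels are $P$-a.s.\ constant, and
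\begin{equation}\label{eq:order}
0<\overline\alpha\le\alpha_*\le\alpha_{**}<\infty .
\end{equation}

Let $A\subseteq(-M,M)^d$ be compact with non-empty interior $\mathring A$. Let $\cD^\alpha_N$ be the event that no path in $E^{\ge\alpha}$ joins $A_N=(NA)\cap\Z^d$ to $S_N=\{x:|x|=\lfloor MN\rfloor\}$. Theorems 5.1 and 7.1 of~\cite{CN} state that, for $P$-a.e.\ $\omega$,
\begin{align}
\liminf_N N^{2-d}\log\PP^\omega[\cD^\alpha_N]&\ge-\tfrac12(\alpha_{**}-\alpha)^2\capa(A) &&\text{if }\alpha<\alpha_{**},\label{eq:CNlow}\\
\limsup_N N^{2-d}\log\PP^\omega[\cD^\alpha_N]&\le-\tfrac12(\overline\alpha-\alpha)^2\capa(\mathring A) &&\text{if }\alpha<\overline\alpha.\label{eq:CNup}
\end{align}
Here $\capa$ is the capacity for the Brownian scaling limit of the walk generated by $\mathcal L^\omega$. Let $h_{\mathring A}$ be the harmonic potential of $\mathring A$ for this Brownian motion. Theorem 7.2 of~\cite{CN} adds that, for $\eta\in C_c(\R^d)$ and $\Delta>0$, the right-hand side of~\eqref{eq:CNup} can be lowered by a positive constant if $\cD^\alpha_N$ is intersected with $\mathcal F_N(\overline\alpha-\alpha)$, where
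\begin{equation}\label{eq:dev}
\mathcal F_N(a)=\Big\{\Big|N^{-d}\sum_x\varphi_x\,\eta(x/N)+a\int h_{\mathring A}\,\eta\Big|\ge\Delta\Big\}.
\end{equation}

Our positive results hold under the following assumption, which covers every i.i.d.\ law on $[\lambda,1]^{\EE_d}$.
\begin{equation}\tag{H}\label{eq:H}
\begin{minipage}{0.85\linewidth}
There are i.i.d.\ variables $(\zeta_z)_{z\in\Z^d}$, an integer $r_*$ and measurable maps $\Phi_i$ such that $\omega_{\{z,z+e_i\}}=\Phi_i((\zeta_{z+y})_{y\in B_{r_*}})$ for all $z$ and $i$. Moreover, $P$ is invariant under permutations and reflections of the coordinates.
\end{minipage}
\end{equation}
In Theorem~\ref{thm:sharp} we prove that~\eqref{eq:H} implies
\begin{equation}\label{eq:main}
\overline\alpha=\alpha_*=\alpha_{**}.
\end{equation}
Consequently, see Theorem~\ref{thm:disc}, if $\capa(A)=\capa(\mathring A)$, then for every $\alpha<\alpha_*$ and $P$-a.e.\ $\omega$,
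\begin{equation}\label{eq:rate}
\lim_{N\to\infty}\frac1{N^{d-2}}\log\PP^\omega[\cD^\alpha_N]=-\frac12(\alpha_*-\alpha)^2\capa(A),
\end{equation}
and conditionally on $\cD^\alpha_N$ the field is pinned to the profile $-(\alpha_*-\alpha)h_{\mathring A}$.

The finite range in~\eqref{eq:H} cannot be dropped. In Theorem~\ref{thm:counter} we construct, for every $d\geq3$ and $\lambda\in(0,1)$, a factor of i.i.d.\ variables with all lattice symmetries such that $\overline\alpha<\alpha_{**}$ and, for an interval of levels $\alpha$ and $P$-a.e.\ $\omega$,
\begin{equation}\label{eq:osc}
\limsup_N\PP^\omega[\cD^\alpha_N]=1,\qquad\liminf_N N^{2-d}\log\PP^\omega[\cD^\alpha_N]<0 .
\end{equation}
Thus in the generality of~\cite{CN} the limit in~\eqref{eq:rate} need not exist. We do not know whether the symmetry in~\eqref{eq:H} can be dispensed with.
\medskip

Let us comment on the proof of~\eqref{eq:main}. The quenched law is Gaussian and positively associated, but it has no symmetry. The annealed law is symmetric, but it is not Gaussian, and we do not know it to be positively associated. The argument of~\cite{DGRS} uses these properties together. We follow another route, which does not rely on their theorem and in particular gives a different proof of it.

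The first ingredient is a set of dimension-free inequalities between quenched and annealed probabilities (Proposition~\ref{prop:env}). They yield an annealed sharp threshold estimate with a gain $\exp\{c\sqrt{\log R}\}$ at scale $R$. The second ingredient is that, below $\alpha_{**}$, two large clusters which come close can be joined at a cost $K=\exp\{(\log R)^{0.4}\}$, everywhere in a box of size $R^2$ (Proposition~\ref{prop:bridge}). With losses that are powers of $K$, we then connect two small boxes inside a region whose size is almost comparable to their distance. As $0.4<\frac12$, the sharp threshold estimate makes this connection very likely, and a two-arm bound lets us concatenate such connections.

Several ideas are borrowed. The finite-range decomposition and the notion of a bridging lemma come from~\cite{DGRS}, and the local modification of pivotal configurations from~\cite{AG}. The use of the inequality of~\cite{OSSS} follows~\cite{DRT,DGRS,Mui}. Proposition~\ref{prop:thr} combines Talagrand's hypercontractive method~\cite{Tal,Cha}, the threshold map of~\cite{MRV} and the averaging trick of~\cite{BKS}. Steering is due to~\cite{GM}. The alternative between a large two-point function and many distinct clusters is in the spirit of~\cite{CMT}, and counting touching points is central in~\cite{DERST}. Two-arm bounds go back to~\cite{AKN,Cerf}, and were combined with sharp thresholds in~\cite{DKT,CMT}. Walls of unit conductance, which we use for~\eqref{eq:osc}, appear for another purpose in~\cite[Remark 3.7]{CN}.
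\medskip

The article is organized as follows. Section~\ref{sec:not} sets up a finite-range approximation and treats the subcritical side. Section~\ref{sec:env} compares quenched and annealed probabilities. Section~\ref{sec:bridge} contains the bridging and gluing estimates, and Section~\ref{sec:low} derives lower bounds on connection probabilities from them. We prove~\eqref{eq:main} and~\eqref{eq:rate} in Section~\ref{sec:sharp}, and~\eqref{eq:osc} in Section~\ref{sec:counter}.

Constants $c,C$ are positive and may change between occurrences. They may depend on $d$, $\lambda$, $P$, and on the levels fixed in the statement at hand. The numbered constants $C_1,C_2$ depend on $d$ only.

\section{Notation and preliminary facts}\label{sec:not}

In this section we represent the field through independent variables and introduce an annealed critical level. Assumption~\eqref{eq:H} is in force in Sections~\ref{sec:not}--\ref{sec:sharp}.

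We write $|\cdot|_2$ for the Euclidean norm and $V^{+r}=\bigcup_{x\in V}B(x,r)$. Distances and diameters refer to the sup-norm unless stated otherwise. The notation ``$V\lr V'$ in $D$'' means that some nearest-neighbor path from $V$ to $V'$ has all its vertices in $D$. A quantity is $\err$ if it decays faster than every power of $R$.

For an arbitrarily oriented edge $e$, let $\nabla_eh$ be the increment of $h$ along $e$. The Dirichlet form $\cE^\omega(h)=\sum_e\omega_e(\nabla_eh)^2$ is the squared Cameron--Martin norm of $\PP^\omega$. In particular, the covariance matrix of $(\nabla_e\varphi)_e$ is at most $1/\lambda$ as a quadratic form. Uniformly in $\omega$, one has (see~\cite{Bar})
\begin{equation}\label{eq:green}
0\le g^\omega(x,y)\le C(1+|x-y|)^{2-d},
\end{equation}
and $\PP^\omega$ satisfies the FKG inequality~\cite{Pitt}. We refer to~\cite{BLMbook} for Gaussian concentration and isoperimetry, tensorization of variance and entropy, and Herbst's argument.
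\medskip

Let $Q=I+\mathcal L^\omega/(8d)$, $\sigma=(8d)^{-1/2}$ and $\omega_x=\sum_{e\ni x}\omega_e$. For a function $W'$ on $\Z^d\cup\EE_d$, set
\[
\Gamma W'(x)=\sqrt{1-\omega_x/(4d)}\;W'(x)+\sigma\sum_{e\ni x}\sqrt{\omega_e}\;W'(e),
\]
so that $\Gamma\Gamma^{T}=Q$. Let $W_k$ and $W_k'$, $k\ge0$, be independent standard white noises on $\Z^d$ and on $\Z^d\cup\EE_d$, independent of $\zeta$. Define
\[
\varphi^\ell=\sigma\sum_{0\le k<\ell/2}Q^k(W_k+\Gamma W'_k),\qquad\varphi=\varphi^\infty .
\]
Given $\omega$, the covariance of $\varphi$ is $\sigma^2\sum_{k\geq0}Q^k=g^\omega$. We write $\PP,\EE$ for the joint (annealed) law and expectation, and $E_P$ for the expectation over the environment. Under $\PP$, the laws of $\varphi$ and $\varphi^\ell$ are invariant under all lattice symmetries. We isolate the white noise $Z=W_0$ by writing $\varphi^\ell=\sigma Z+\chi^\ell$ and $\varphi=\sigma Z+\chi$.

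Let $\xi_z$ consist of $\zeta_z$ and all Gaussian variables attached to $z$ and to the edges $\{z,z+e_i\}$. The $\xi_z$ are i.i.d., and for $\ell\ge2r_*+4$,
\begin{equation}\label{eq:range}
\varphi^\ell_x\text{ and }\chi^\ell_x\text{ are functions of }(\xi_z)_{z\in B(x,\ell)} .
\end{equation}
The uniform heat kernel bound $Q^k(x,x)\le Ck^{-d/2}$, see~\cite{Bar}, shows that $\varphi_x-\varphi^\ell_x$ has conditional variance at most $C\ell^{-1/2}$. Hence
\begin{equation}\label{eq:trunc}
\PP[|\varphi_x-\varphi^\ell_x|>\delta]\le2\exp\{-c\delta^2\sqrt\ell\},\qquad\delta>0 .
\end{equation}

Put $\pi_L(\alpha)=\PP[B_L\lr\partial B_{2L}\inn E^{\ge\alpha}]$ and
\[
\alpha_c=\inf\{\alpha:\liminf_L\pi_L(\alpha)=0\}.
\]
In view of~\eqref{eq:order}, our aim is to prove $\alpha_{**}\le\alpha_c\le\overline\alpha$. The first inequality comes from a standard renormalization.

\begin{lem}\label{lem:sub}
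If $\beta>\alpha_c$, then $\pi_L(\beta)\le Ce^{-L^c}$ for all $L\geq1$.
\end{lem}

\begin{proof}
A path from $B_{10L}$ to $\partial B_{20L}$ crosses two translates of the annulus $B_{2L}\setminus B_L$, centered at points of $L\Z^d\cap B_{20L}$ at distance at least $10L$. For the field $\varphi^L$ these crossings are independent. Using~\eqref{eq:trunc} with $\delta=L^{-1/8}$, we find $a=a(d)$ such that, for large $L$ and all $\alpha$,
\[
\pi_{10L}(\alpha+2L^{-1/8})\le a\,\pi_L(\alpha)^2+e^{-L^{1/5}} .
\]
Choose $\alpha<\beta$ and an arbitrarily large $L_0$ with $2a\pi_{L_0}(\alpha)\le e^{-1}$, and let $L_k=10^kL_0$. Since $10^{1/5}>3/2$, induction gives $2a\pi_{L_k}(\alpha+2\sum_{i<k}L_i^{-1/8})\le\exp\{-(3/2)^k\}$. For large $L_0$ all these levels are below $\beta$. Finally, $\pi_L\le C\pi_{L_k}$ for $L\in[L_{k+1},L_{k+2}]$, by covering $B_L$ with translates of $B_{L_k}$.
\end{proof}

Below $\alpha_c$, a union bound gives
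\begin{equation}\label{eq:arm}
\PP[0\lr\partial B_j\inn E^{\ge\alpha}]\ge cj^{-d},\qquad j\ge1,\ \alpha<\alpha_c .
\end{equation}
We shall use it in the following form, compare with~\cite{Cerf}.

\begin{lem}\label{lem:links}
Let $\alpha<\alpha_c$, $r\ge1$ and $x,y\in B_r$. There are $x=x_0,\dots,x_m=y$ in $B_{2r}$, with $m\le3d$, such that $\PP[x_{i-1}\lr x_i\inn E^{\ge\alpha}\cap B_{2r}]\ge cr^{-2d}$ for $1\le i\le m$.
\end{lem}

\begin{proof}
By~\eqref{eq:arm} and symmetry, for each $j\geq1$ there is $v$ with $v_1=|v|=j$ such that $0\lr v$ in $E^{\ge\alpha}\cap B_j$ with probability at least $cj^{-2d}$. By reflection, the same holds for $2je_1\lr v$ in $E^{\geq\alpha}\cap B(2je_1,j)$. So two steps realize any displacement $\pm2je_i$. We adjust the coordinates one at a time, staying in $B_r$ after each pair of steps, and finish with at most $d$ unit steps.
\end{proof}

\section{Comparison of quenched and annealed probabilities}\label{sec:env}

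In this section we show that the fluctuations created by the conductances are controlled by those of the field, and we deduce a sharp threshold estimate. The variance under $\PP^\omega$ is denoted by $\Var^\omega$.

\begin{prop}\label{prop:env}
Let $F:\R^{\Z^d}\to[0,1]$ be a measurable function of finitely many coordinates, and put $f(\omega)=\EE^\omega[F]$ and $\bar f=\EE[F]$. Assume $\bar f>0$. With constants not depending on $F$,
\begin{align}
\Var_\PP(F)&\le C\,E_P[\Var^\omega(F)],\label{eq:var}\\
E_P[f^p]&\le\bar f^{\,1+c(p-1)}, &&1\le p\le2,\label{eq:hyp}\\
P[f\le e^{-a}]&\le C(k)\,\bar f^{-1}\big(1+\log(1/\bar f)\big)^ka^{-k}, &&a>0,\ k\ge1.\label{eq:tail}
\end{align}
\end{prop}

\begin{proof}
The covariance matrices of the relevant coordinates range over a compact set of invertible matrices, so $f$ is bounded away from zero. Let $\omega^z$ be the environment obtained by resampling $\zeta_z$, and let $\widehat\omega^z=\omega\vee\omega^z$. For a function $G$ of the environment, write $G_z=G(\omega^z)$ and $\widehat G_z=G(\widehat\omega^z)$. The pair $(\omega,\omega^z)$ is exchangeable. We let $E_P$ also average over the resampling.
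\smallskip

\noindent\textbf{Step 1: Raising the conductances.} Fix $\omega$ and all $\omega^z$. The vector $b^z=\widehat\omega^z-\omega$ has entries in $[0,1]$ and is supported on a set $I_z$ of edges within bounded distance of $z$. The density $\rho_z$ of $\PP^{\widehat\omega^z}$ with respect to $\PP^\omega$ is proportional to $\exp\{-\frac12\sum_eb^z_e(\nabla_e\varphi)^2\}$. By Jensen's inequality the normalizing constant lies in $[c,1]$. Hence
\begin{equation}\label{eq:rho}
-\tfrac12\sum_{e\in I_z}(\nabla_e\varphi)^2\le\log\rho_z\le C,
\end{equation}
and $\rho_z$ is a $C$-Lipschitz function of $(\nabla_e\varphi)_{e\in I_z}$. For finitely supported $(a_z)$, the variable $S=\sum_za_z(\rho_z-1)$ is therefore a centered, $C\|a\|_2$-Lipschitz function of a standard Gaussian vector. Thus
\[
\EE^\omega[S^2]\le C\|a\|_2^2,\qquad\EE^\omega[e^S]\le e^{C\|a\|_2^2},\qquad\EE^\omega[FS]=\sum_za_z(\widehat f_z-f).
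\]
By Cauchy--Schwarz and duality, $\sum_z(\widehat f_z-f)^2\le C\Var^\omega(F)$. The Efron--Stein inequality and exchangeability give $\Var_P(f)\le2\sum_zE_P[(\widehat f_z-f)^2]$, and~\eqref{eq:var} follows.
\smallskip

\noindent\textbf{Step 2: A multiplicative bound.} Put $t_z=\log(\widehat f_z/f)$, which is at most $C$ by~\eqref{eq:rho}, and $\psi(t)=t^2\wedge|t|$. We claim that
\begin{equation}\label{eq:mult}
\sum_z\psi(t_z)\le C\log(1/f).
\end{equation}
Let $\nu$ be the probability measure with density $F/f$ with respect to $\PP^\omega$. For any $H$, Jensen's inequality gives $\nu[H]\le\log(1/f)+\log\EE^\omega[e^H]$. Taking $H=S$ and optimizing over $a$, we get $\sum_z(e^{t_z}-1)^2\le C\log(1/f)$. This bounds the terms of~\eqref{eq:mult} with $t_z\ge-1$, and shows that $J=\{z:t_z<-1\}$ has at most $C\log(1/f)$ elements. Now take $H=\frac\lambda4\sum_{e\in I}(\nabla_e\varphi)^2$ with $I=\bigcup_{z\in J}I_z$, so that $\EE^\omega[e^H]\le2^{|I|/2}$. Since $t_z=\log\nu[\rho_z]\ge\nu[\log\rho_z]$, \eqref{eq:rho} gives $\sum_{z\in J}|t_z|\le C\nu[H]\le C\log(1/f)$. This proves~\eqref{eq:mult}.
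\smallskip

\noindent\textbf{Step 3: An entropy inequality.} Let $G$ be bounded between positive constants, and suppose that $\widehat G_z\le b\,G$ for all $z$, with $b\ge1$. By exchangeability also $\widehat G_z\le b\,G_z$. We claim that
\begin{equation}\label{eq:ent}
\Ent_P(G)\le C(b)\sum_zE_P\big[G\,\psi(\log(\widehat G_z/G))\big].
\end{equation}
Tensorization gives $\Ent_P(G)\le\frac12\sum_zE_P[(G-G_z)\log(G/G_z)]$. So it suffices to check that, for $u\ge v>0$ and $0<w\le bv$,
\[
(u-v)\log(u/v)\le u\,\psi(\log(u/v))\le C(b)\big(u\,\psi(\log(w/u))+v\,\psi(\log(w/v))\big).
\]
The first inequality is elementary. If $u\le2bv$, the second follows from $\psi(s+t)\le4\psi(s)+4\psi(t)$. Otherwise $\log(u/w)\ge\log2$, so $\log(u/v)\le\log(u/w)+\log b\le C(b)\log(u/w)$.
\smallskip

\noindent\textbf{Step 4: Conclusion.} For $p\in[1,2]$, \eqref{eq:mult} and~\eqref{eq:ent} give $\Ent_P(f^p)\le CE_P[f^p\log(1/f)]$. In terms of $u(p)=-\log E_P[f^p]$ this reads $u-pu'\le Cu'$. Hence $u(p)\ge u(1)(1+c(p-1))$, which is~\eqref{eq:hyp}.

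Next let $Y=1+\log(1/f)$, so that $\widehat Y_z=Y-t_z\ge1$. Since $-CY\le t_z\le C$, the ratio $\widehat Y_z/Y$ lies in $[c,C]$. By~\eqref{eq:mult},
\[
\sum_z\log^2(\widehat Y_z/Y)\le CY^{-2}\sum_zt_z^2\le C.
\]
So~\eqref{eq:ent} gives $\Ent_P(Y^\theta)\le C(k)\theta^2E_P[Y^\theta]$ for $|\theta|\le k$. Herbst's argument, applied to $\pm\log Y$, yields $E_P[Y^k]E_P[Y^{-k}]\le C(k)$. With probability at least $\bar f/2$ one has $f\ge\bar f/2$, and then $Y\le2(1+\log(1/\bar f))$. Therefore $E_P[Y^k]\le C(k)\bar f^{-1}(1+\log(1/\bar f))^k$, and Markov's inequality gives~\eqref{eq:tail}.
\end{proof}

The next lemma allows us to condition on everything except the white noise $Z$.

\begin{lem}\label{lem:white}
Let $\cA\subseteq\R^{\Z^d}$ be increasing and depend on finitely many coordinates. Let $\eps>0$, $a\ge1$, and let $\omega$ satisfy $\PP^\omega[\cA]\ge e^{-a}$. Given $\omega$, with probability at least $1-e^{-a}$,
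\[
\PP[\varphi+\eps\in\cA\mid\omega,\chi]\ge\exp\{-C(\eps)a^3\}.
\]
\end{lem}

\begin{proof}
Let $\phi(\chi)$ be the probability, over $Z$ only, that $\sigma Z+\chi\in\cA$. The set $\{\phi\ge e^{-a}/2\}$ has probability at least $e^{-a}/2$. By Gaussian isoperimetry, with probability at least $1-e^{-a}$ we have $\chi=\chi_0+h$, where $\chi_0$ is in this set and $h$ results from a shift of the noises of norm at most $C\sqrt a$. Then $h$ is in the Cameron--Martin space of $\PP^\omega$ and $\cE^\omega(h)\le Ca$. The Sobolev inequality gives $\sum_x|h(x)|^{2d/(d-2)}\le Ca^3$. So $h_1=|h|1_{\{|h|>\eps\}}$ satisfies $\|h_1\|_2^2\le C(\eps)a^3$. By monotonicity, the Cameron--Martin formula for $Z$ and Cauchy--Schwarz,
\[
\phi(\chi+\eps)\ge\phi(\chi_0-h_1)\ge\phi(\chi_0)^2\exp\{-\|h_1\|_2^2/\sigma^2\}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:thr}
Let $\Lambda$ be a box, $V_1,V_2\subseteq\Lambda$ non-empty, $s\ge2$ an integer, $\alpha\in\R$ and $\eps>0$. With constants not depending on any of these,
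\[
\PP\big[V_1\lr V_2\inn E^{\ge\alpha+\eps}\cap\Lambda\big]\;\PP\big[V_1^{+2s}\not\lr V_2^{+2s}\inn E^{\ge\alpha}\cap\Lambda^{+2s}\big]\le C\exp\{-c\,\eps\sqrt{\log s}\}.
\]
\end{prop}

\begin{proof}
For $w\in B_s$, let $\Theta_w$ be the maximum of $\min_{x\in\gamma}\varphi_x$ over the paths $\gamma$ from $w+V_1^{+s}$ to $w+V_2^{+s}$ in $w+\Lambda^{+s}$. Let $\Theta$ be the average of the $\Theta_w$. The first event in the statement implies $\Theta\ge\alpha+\eps$, and the second implies $\Theta<\alpha$.

Each $\Theta_w$ is Lipschitz, and its gradient is almost surely the indicator of a single site. So $\nu_x=\partial\Theta/\partial\varphi_x$ is a probability vector. By translation invariance of $\PP$, $\EE[\nu_x]\le|B_s|^{-1}\le1/s$.

Fix $\beta\in\R$ and $\delta>0$. Let $F=0\vee((\Theta-\beta)/\delta)\wedge1$, $\mathcal M=\{\beta<\Theta<\beta+\delta\}$ and $a_x=1_{\mathcal M}\nu_x$. Let $(U_t)$ be the Ornstein--Uhlenbeck semigroup of $\PP^\omega$. The Gaussian covariance identity (see~\cite{Cha}) and~\eqref{eq:var} give
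\[
\Var_\PP(F)\le\frac C{\delta^2}\int_0^\infty e^{-t}J(t)\,dt,\qquad J(t)=E_P\Big[\sum_{x,y}g^\omega(x,y)\,\EE^\omega[a_x\,U_ta_y]\Big].
\]
Let $D\ge1$. By~\eqref{eq:green}, the pairs with $|x-y|>D$ contribute at most $C\,\PP[\mathcal M]/D$ to $J(t)$. For the other pairs we use Cauchy--Schwarz and Nelson's hypercontractivity. With $p=2/(1+e^{-t})$ and $0\le a_x\le1$, they give
\[
2\,\EE^\omega[a_x\,U_ta_y]\le\|U_{t/2}a_x\|_2^2+\|U_{t/2}a_y\|_2^2\le\EE^\omega[a_x]^p+\EE^\omega[a_y]^p .
\]
By~\eqref{eq:hyp}, $E_P[\EE^\omega[a_x]^p]\le\EE[a_x]\,s^{-c(t\wedge1)}$. Since $\sum_x\EE[a_x]=\PP[\mathcal M]$, we get
\[
J(t)\le C\,\PP[\mathcal M]\big(D^{-1}+D^2s^{-c(t\wedge1)}\big).
\]
We optimize over $D$ and integrate over $t$, and obtain
\[
\PP[\Theta\le\beta]\,\PP[\Theta\ge\beta+\delta]\le\Var_\PP(F)\le\frac{C}{\delta^2\log s}\,\PP[\mathcal M].
\]
Choose $\delta=(C/\log s)^{1/2}$, and let $u=\PP[\Theta\le\beta]$ and $v=\PP[\Theta\le\beta+\delta]$. Then $u(1-v)\le v-u$, that is, $v(1-u)\ge2u(1-v)$. So the odds of $\{\Theta\le\beta\}$ at least double when $\beta$ increases by $\delta$. It follows that $\PP[\Theta\le\alpha]\,\PP[\Theta>\alpha+j\delta]\le2^{-j}$ for all $j\geq0$, which proves the claim.
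\end{proof}

\section{Bridging and gluing of large clusters}\label{sec:bridge}

In this section we show that, below $\alpha_c$, large clusters which come close to each other can be joined at a small cost. The main results are Propositions~\ref{prop:bridge}, \ref{prop:piv} and~\ref{prop:glue}.

Let $\kappa\in(0,1)$ be a number depending only on $d$, to be chosen in~\eqref{eq:kappa}. To a large integer $R$ we attach
\begin{equation}\label{eq:scales}
\ell=\lceil\log^4R\rceil,\quad n=\lceil(\log R)^{3+5/\kappa}\rceil,\quad K=\exp\{(\log R)^{0.4}\},\quad X_\alpha=\{x:\varphi^\ell_x\ge\alpha\}.
\end{equation}
Any fixed power of $n$ is $o(K)$, and $K=R^{o(1)}$. The sites of $X=X_\alpha$ are called open. By~\eqref{eq:trunc}, for fixed $\eps>0$,
\begin{equation}\label{eq:close}
\PP\big[|\varphi-\varphi^\ell|\le\eps\text{ on }B_{2R^2}\big]=1-\err .
\end{equation}
Hence~\eqref{eq:arm} and Lemma~\ref{lem:links} also hold for $X_\alpha$ at scales up to $R^2$, when $\alpha<\alpha_c$ and $R$ is large.

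Let $\bP,\bE$ denote the conditional law and expectation given $(\omega,\chi^\ell)$. Under $\bP$, the sites are open independently, with probabilities $p_x=p_x(\alpha)=\bP[\sigma Z_x\ge\alpha-\chi^\ell_x]$. These are Gaussian tails, so
\begin{equation}\label{eq:px}
c\,p_x(1-p_x)\le-\frac{dp_x}{d\alpha}\le C.
\end{equation}
Throughout the section we fix $\alpha_0<\alpha_c$. All estimates are uniform in $\alpha\le\alpha_0$ and hold for large $R$.

\subsection{A bridging estimate}

\begin{prop}\label{prop:bridge}
There is an event $\cG$, determined by $(\omega,\chi^\ell)$ and of probability $1-\err$, on which the following holds. For all $z\in B_{R^2}$ and all connected sets $V_1,V_2$ of diameter at least $n$ that meet $B(z,3n)$,
\[
\bP[V_1\lr V_2\inn X\cap B(z,7n)]\ge1/K .
\]
\end{prop}

\begin{proof}
We may take $\alpha=\alpha_0$. By a cube we mean a set $w+[0,r]^d$, where $r\in[\ell,n]$ is a power of $2$ and $w\in r\Z^d$. It is \emph{good} if
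\[
\bP[x\lr y\inn X\cap B(w,2r)]\ge\exp\{-(\log R)^{0.01}\}\qquad\text{for all }x,y\in B(w,r),
\]
and \emph{bad} otherwise. By~\eqref{eq:range}, this depends only on the $\xi_u$ with $u\in B(w,3r)$.
\smallskip

\noindent\textbf{Step 1: Bad cubes are rare.} Choose $\eps>0$ with $\alpha_0+2\eps<\alpha_c$, and let $a=(\log R)^{0.003}$. Fix $x,y\in B(w,r)$. We apply~\eqref{eq:tail} to each of the events provided by Lemma~\ref{lem:links} at level $\alpha_0+2\eps$. As $n$ is a power of $\log R$, we can choose $k$ so that the bound in~\eqref{eq:tail} is at most $n^{-5d}$. By the FKG inequality for $\PP^\omega$, outside a set of $P$-measure $3dn^{-5d}$,
\[
\PP^\omega[x\lr y\inn E^{\ge\alpha_0+2\eps}\cap B(w,2r)]\ge e^{-3da}.
\]
We then use Lemma~\ref{lem:white}, and replace $\chi$ by $\chi^\ell$ using~\eqref{eq:trunc}. Each of these steps lowers the level by $\eps$. Since $Ca^3\le(\log R)^{0.01}$, a union bound over $x,y$ shows that a cube is bad with probability at most $n^{-2d}$.

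Let $t=\lceil(\log R)^{1.1}\rceil$. Let $\cG$ be the event that, for every $z\in B_{R^2}$ and every $r$, fewer than $7^dt$ bad cubes of side $r$ have their corner $w$ in $B(z,6n)$. Among $7^dt$ cubes of side $r$, there are $t$ whose corners agree modulo $7r$, and these are independent. Hence $\PP[\cG^c]\le CR^{2d}(\log n)(Cn^{-d})^t=\err$.
\smallskip

\noindent\textbf{Step 2: A short chain of good cubes.} We work on $\cG$ and only consider cubes with corner in $B(z,6n)$. Let $r_1<2\ell$ be the smallest side. The set $V_i$ contains points at each distance $0,1,\dots,\lfloor n/2\rfloor$ from a given point of $V_i\cap B(z,3n)$. Since $t^2r_1=o(n)$, we can choose $x_i\in V_i\cap B(z,4n)$ at distance at least $tr_1$ from all bad cubes of side $r_1$.

Let $v$ be uniform in the real box $z+[-4n,4n]^d$, and let $\gamma$ be the union of the segments $[x_1,v]$ and $[v,x_2]$. A cube of side $r$ at distance $D$ from $x_i$ meets $[x_i,v]$ with probability at most $C(r/(r+D))^{d-1}$. So the expected number of bad cubes of side $r_1$ meeting $\gamma$ is at most $Ct^{2-d}$. For any side $r$, at most $Cj^{d-1}$ cubes lie at a distance in $[(j-1)r,jr)$ from $x_i$. As there are at most $7^dt$ bad cubes of side $r$, the expected number of them meeting $\gamma$ is at most $Ct^{1/d}$. We can thus fix $v$ so that $\gamma$ meets no bad cube of side $r_1$, and at most $Ct^{1/3}\log n$ bad cubes in total.

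Each point of $\gamma$ lies in a good cube of side $r_1$. Take the largest good cube containing the latter. Either it has the maximal side, or its dyadic parent is bad and meets $\gamma$. Therefore $\gamma$ is covered by at most $Ct^{1/3}\log n$ good cubes. Among them is a chain from $x_1$ to $x_2$ in which consecutive cubes intersect, and hence share a lattice point. By the Harris inequality for $\bP$,
\[
\bP[x_1\lr x_2\inn X\cap B(z,7n)]\ge\exp\{-Ct^{1/3}(\log n)(\log R)^{0.01}\}\ge1/K.\qedhere
\]
\end{proof}

\subsection{Local modifications}

Let $\Lambda\subseteq B_{R^2}$ be a box and $W\subseteq\Lambda$ a deterministic set, possibly empty. Call clusters the components of $(X\cup W)\cap\Lambda$. We condition $\bP$ on the clusters of two or three given sites being $V_1,V_2$ and possibly $V_3$. Assume that their union $V$ contains $W$, and write $\bP_V$ for the conditioned law. The conditioning says exactly that $V\setminus W$ is open and $\partial V\cap\Lambda$ is closed, so the $Z_x$ remain independent under $\bP_V$. For $D\subseteq\Lambda$, let
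\[
q=\bP[V_1\lr V_2\inn V\cup(X\cap D)],
\]
where there is no conditioning and the $V_i$ are treated as fixed sets. Put $p_U=\prod_{u\in U}p_u$.

\begin{lem}\label{lem:surgery}
In this setting,
\begin{equation}\label{eq:surg1}
q\le\sum_{U\subseteq D,\,|U|\le9}p_U\,\bP_V[V_1\lr V_2\inn V\cup U\cup(X\cap D)].
\end{equation}
Moreover, for $\beta<\alpha$ there is $c'>0$, depending only on $\alpha-\beta$ and $d$, such that
\begin{equation}\label{eq:surg2}
\bP_V[V_1\lr V_2\inn V\cup(X_\beta\cap D)]\ge c'q .
\end{equation}
\end{lem}

\begin{proof}
Under $\bP_V$, resample the states of the sites of $V\cup(\partial V\cap\Lambda)$. The result $X''$ has law $\bP$, so $V_1\lr V_2$ in $V\cup(X''\cap D)$ with probability $q$. On this event, contract each $V_i$ to a vertex and take a shortest connecting path. It contains at most three neighbors of each contracted vertex. So the set $U$ of its sites in $\partial V$ has at most nine elements, and its other sites are in $V$ or in $X\cap D$. The resampled states are independent of $X$, and a union bound over $U$ gives~\eqref{eq:surg1}.

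By~\eqref{eq:px}, $1-p_x(\beta)\le(1-p_x(\alpha))\exp\{-c(\alpha-\beta)p_x(\alpha)\}$. So a site $x\in\partial V\cap\Lambda$ belongs to $X_\beta$ with $\bP_V$-probability at least $c''p_x(\alpha)$. On $D\setminus V$, the set $X_\beta$ thus dominates the configuration obtained from $X''$ by keeping each site of $\partial V$ with probability $c''$. This gives~\eqref{eq:surg2} with $c'=(c'')^9$.
\end{proof}

For an increasing function $F$ of $X\cap\Lambda$, set $I_u(F)=p_u\bE[F(X\cup\{u\})-F(X)]$. Then
\begin{equation}\label{eq:russo}
p_U\,\bE[F(X\cup U)-F(X)]\le\sum_{u\in U}I_u(F),\qquad\sum_{u\in\Lambda}I_u(F)\le-C\frac d{d\alpha}\bE[F(X_\alpha)].
\end{equation}
For the first inequality, add the sites of $U$ one at a time, and use that $p_{U'}\bE[G(X\cup U')]=\bE[G(X);U'\subseteq X]\le\bE[G(X)]$ for $G\ge0$. The second is Russo's formula combined with~\eqref{eq:px}.

Let $S,T\subseteq\Lambda$ be connected sets of diameter at least $n$. We write $S\Leftrightarrow T$ if they lie in the same component of $(X\cup S\cup T)\cap\Lambda$, and put $\tau_\alpha(S,T)=\PP[S\Leftrightarrow T]$. Let $\Piv_z$ be the event that the components of $S$ and $T$ are different and both meet $B(z,3n)$.

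\begin{prop}\label{prop:piv}
Uniformly in $\Lambda$, $S$ and $T$,
\[
\sum_{z:\,B(z,7n)\subseteq\Lambda}\PP[\Piv_z]\le-K^2\frac d{d\alpha}\tau_\alpha(S,T)+\err .
\]
\end{prop}

\begin{proof}
Take $W=S\cup T$, $D=B(z,7n)$, and let $F$ be the indicator of $\{S\Leftrightarrow T\}$. On $\cG$, condition on values of the clusters of $S$ and $T$ for which $\Piv_z$ occurs. Then $q\ge1/K$ by Proposition~\ref{prop:bridge}. We average~\eqref{eq:surg1} over these values and use~\eqref{eq:russo}:
\[
\bP[\Piv_z]\le K\sum_{U\subseteq D,\,|U|\le9}p_U\bE[F(X\cup U)-F(X)]\le CKn^{9d}\sum_{u\in B(z,7n)}I_u(F).
\]
It remains to sum over $z$, apply~\eqref{eq:russo} again, and take expectations.
\end{proof}

\subsection{Gluing}

The next proposition replaces the FKG inequality for $\PP$. It rests on the following consequence of~\eqref{eq:range}.
\begin{equation}\label{eq:fresh}
\begin{minipage}{0.85\linewidth}
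Condition $\PP$ on an event determined by the states of the sites in $V^{+1}$, and resample $\xi_z$ for $z\in V^{+(\ell+1)}$. The new configuration $X'$ has the unconditioned law of $X$, and agrees with $X$ outside $V^{+n}$.
\end{minipage}
\end{equation}

\begin{prop}\label{prop:glue}
Let $S,T_1,T_2\subseteq\Lambda$ be connected sets of diameter at least $n$. Let $\Lambda'$ satisfy $(\Lambda')^{+7n}\subseteq\Lambda$, and let $k>0$, $\delta\in(0,1]$. Denote by $N(V)$ the number of components of $X\cap\Lambda'$ that meet both $V^{+3n}$ and $T_2$. Suppose that $\EE[N(V)]\ge k$ at all levels in $[\alpha-\delta,\alpha]$, for every connected $V$ with $S\subseteq V\subseteq\Lambda$ that meets $T_1^{+1}$. Then
\[
\tau_{\alpha-\delta}(S,T_2)\ge(1-e^{-k\delta/K^2})\,\tau_\alpha(S,T_1)-\err .
\]
\end{prop}

\begin{proof}
Fix a level $\beta\in[\alpha-\delta,\alpha]$, and let $\Piv_z$ refer to the pair $S,T_2$. The component of $S$ in $(X\cup S)\cap\Lambda$ determines the event $\{S\Leftrightarrow T_1,\ S\not\Leftrightarrow T_2\}$. Condition on a value $V$ of this component for which the event occurs, and let $X'$ be as in~\eqref{eq:fresh}.

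In each component of $X'\cap\Lambda'$ that meets $V^{+3n}$ and $T_2$, follow a path from $T_2$ up to its first site $z$ in $V^{+3n}$. Either $z\in T_2$, or this path avoids $V^{+n}$ and so lies in $X$. In both cases $\Piv_z$ occurs. Different components give different sites $z$. Hence
\[
\sum_{z\in\Lambda'}\PP[\Piv_z]\ge k\,\PP[S\Leftrightarrow T_1,\ S\not\Leftrightarrow T_2]\ge k\big(\tau_\alpha(S,T_1)-\tau_\beta(S,T_2)\big).
\]
Together with Proposition~\ref{prop:piv}, this is a linear differential inequality for $\beta\mapsto\tau_\beta(S,T_2)$. Integrating it proves the claim.
\end{proof}

\section{Lower bounds on connection probabilities}\label{sec:low}

In this section we improve the polynomial bound~\eqref{eq:arm} to a power of $K$, first for the one-arm event and then for the connection of two small boxes. We keep the notation~\eqref{eq:scales}.

\begin{lem}\label{lem:osss}
If $\alpha<\alpha_c$ and $R$ is large, then $\PP[0\lr\partial B_{R/2}\inn X_\alpha]\ge K^{-4}$.
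\end{lem}

\begin{proof}
Let $\Lambda=B_{R^2}$ and $\theta_r(\beta)=\tau_\beta(B_n,\Lambda\setminus B_r)$. By a union bound over $B_{n+1}$, it suffices to show that $\theta_R(\alpha)\ge K^{-3}$. Suppose this fails. Put $r=\lceil RK^3\rceil$, fix $\alpha'\in(\alpha,\alpha_c)$, and let $\beta\in[\alpha,\alpha']$.

We use the inequality of~\cite{OSSS} for general product spaces, see~\cite{DRT}. It states that if a randomized algorithm determines an event $\cA$ of the independent variables $\xi_z$, then
\[
\PP[\cA](1-\PP[\cA])\le\sum_z\PP[\xi_z\text{ is revealed}]\;\PP[\text{resampling $\xi_z$ changes }1_\cA].
\]
Let $\cA=\{B_n\Leftrightarrow\Lambda\setminus B_r\}$ at level $\beta$. The algorithm picks $j$ uniformly in $\{n+1,\dots,r\}$ and explores the components of $X\cap B_r$ that meet $\{x:|x|=j\}$. To find the state of a site $x$, it reveals $\xi_z$ for $z\in B(x,\ell)$.

If $\xi_z$ is revealed and $||z|-j|>R$, then an open path joins $B(z,\ell+1)$ to the complement of $B(z,R)$. So each $\xi_z$ is revealed with probability at most $\theta_R(\alpha)+(2R+1)/(r-n)\le4K^{-3}$. Only the $\xi_z$ with $z\in B_{r+\ell}$ affect $\cA$. If $\cA$ fails but holds after resampling $\xi_z$, then $\Piv_z$ occurs, so by symmetry the second factor above is at most $2\PP[\Piv_z]$. Since $\theta_r(\beta)\le\frac12$, Proposition~\ref{prop:piv} gives
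\[
\theta_r'(\beta)\le-cK\theta_r(\beta)+\err,\qquad\beta\in[\alpha,\alpha'].
\]
Hence $\theta_r(\alpha')\le e^{-cK}+\err=\err$. This contradicts~\eqref{eq:arm} and~\eqref{eq:close}.
\end{proof}

\begin{prop}\label{prop:steer}
Let $\alpha<\alpha_c$ and let $R$ be large. There are $r\in[R^\kappa,R]$ and $x\in\Z^d$ with $r/K^{20}\le|x|\le4r$ such that, with $s=\lceil r^\kappa\rceil+1$,
\[
\PP[B_s\lr B(x,s)\inn X_\alpha\cap B_{4r}]\ge K^{-20}.
\]
\end{prop}

\begin{proof}
Suppose not. Then, at every level $\beta\ge\alpha$,
\begin{equation}\label{eq:small}
\PP[0\lr x\inn X_\beta\cap B_{4r}]\le K^{-20}\qquad\text{for }r\in[R^\kappa,R],\ |x|\ge r/K^{20}.
\end{equation}
We use this to steer the cluster of $S=B_n$ towards $y=Re_1$, inside $\Lambda=B_{4R}$. Fix $\alpha'\in(\alpha,\alpha_c)$. Put $\gamma=1/(8d^2)$, $r_j=(1-\gamma)^jR$ and $T_j=\{w\in\Z^d:|w-y|_2\le r_j\}$. Let $J\le C\log R$ be the first index with $r_J\le R^\kappa$.

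We first claim that, for $0\le j<J$ and $|v-y|_2\le(1+\gamma)r_j$,
\begin{equation}\label{eq:step}
\PP[v\lr T_{j+1}\inn X_{\alpha'}\cap B(v,r_j/2)]\ge K^{-5}.
\end{equation}
Let $m=\lfloor r_j/d^{3/2}\rfloor$ and $\rho=|v-y|_2$. Choose $i$ with $|v_i-y_i|\ge\rho/\sqrt d$. Consider the sites $w$ with $|w-v|=|w_i-v_i|=m$ such that $(w_l-v_l)(y_l-v_l)\geq0$ for all coordinates $l$. By Lemma~\ref{lem:osss} and symmetry, $v$ is joined to one of them in $X_{\alpha'}\cap B(v,m)$ with probability at least $K^{-4}/(d2^d)$. Such a site satisfies $|w-y|_2^2\le\rho^2-2m\rho/\sqrt d+dm^2$. This bound is convex in $\rho$. It is at most $r_j^2/d^2$ at $\rho=0$, and at most $(1-6\gamma)r_j^2+Cr_j$ at $\rho=(1+\gamma)r_j$. Hence $w\in T_{j+1}$, and~\eqref{eq:step} follows.

The case $j=0$, $v=0$ gives $\tau_{\alpha'}(S,T_1)\ge K^{-5}$. Now let $1\le j<J$, and let $V\supseteq S$ be connected and meet $T_j^{+1}$. Then $V$ has diameter at least $cR$. So it contains $k=\lceil K^{10}\rceil$ sites $v_1,\dots,v_k$ with $|v_i-y|_2\le(1+\gamma)r_j$, at mutual distances at least $cr_j/k\ge r_j/K^{20}$. Take $\Lambda'=B(y,2r_j)$, which contains $B(v_i,r_j/2)$ and is contained in $B(v_i,4r_j)$.

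The number of components of $X\cap\Lambda'$ meeting $V$ and $T_{j+1}$ is at least the number of $v_i$ joined to $T_{j+1}$ in $X\cap\Lambda'$, minus the number of pairs $\{v_i,v_{i'}\}$ joined to each other there. By~\eqref{eq:small} and~\eqref{eq:step}, at all levels in $[\alpha,\alpha']$ its expectation is at least
\[
kK^{-5}-k^2K^{-20}\ge K^4 .
\]
We apply Proposition~\ref{prop:glue} to $T_j,T_{j+1}$ for $j=1,\dots,J-1$, with $\delta=1\wedge((\alpha'-\alpha)/J)$. This gives
\[
\tau_\alpha(S,T_J)\ge(1-e^{-K})^JK^{-5}-\err\ge K^{-6}.
\]
So the conclusion of the proposition holds with $r=R$ and $x=y$, a contradiction.
\end{proof}

\section{Equality of the critical levels and asymptotics of disconnection}\label{sec:sharp}

In this section we prove a two-arm bound and use it to build a cluster that comes close to every point of a box. We then deduce the main Theorems~\ref{thm:sharp} and~\ref{thm:disc}.

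\subsection{A two-arm bound}

\begin{lem}\label{lem:two}
There is $C_1$ such that, for $\alpha<\alpha_c$, large $R$, $K\le s\le R$ and $x,y\in B_s$, one has $\tau_\alpha(B(x,n),B(y,n))\ge s^{-C_1}$, where $\Lambda=B_{3s}$.
\end{lem}

\begin{proof}
Fix $\alpha'\in(\alpha,\alpha_c)$, and take $x_0,\dots,x_m$ from Lemma~\ref{lem:links} for $X_{\alpha'}$ with $r=s$. Apply Proposition~\ref{prop:glue} for $i=1,\dots,m$ with $S=B(x,n)$, $T_1=B(x_{i-1},n)$, $T_2=B(x_i,n)$, $\Lambda'=B_{2s}$ and $\delta=1\wedge((\alpha'-\alpha)/3d)$. Its hypothesis holds with $k=cs^{-2d}$, since $x_{i-1}\in V^{+3n}$. We start from $\tau_{\alpha'}(S,S)=1$, and each step costs a factor at least $cs^{-2d}K^{-2}\ge s^{-2d-3}$, up to an error $\err$.
\end{proof}

Let $\Two(s,m)$ be the event that two different components of $X\cap B_{3m}$ meet both $B_s$ and $\{x:|x|=3m\}$.

\begin{prop}\label{prop:twoarm}
There is $C_2\ge10$, not depending on $\kappa$, with the following property. For $\alpha<\alpha'<\alpha_c$, large $R$, and integers $s\ge K$ and $10s\le m\le R$, there is a level $\beta\in[\alpha,\alpha']$ at which $\PP[\Two(s,m)]\le s^{C_2}/m$.
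\end{prop}

\begin{proof}
Let $\Lambda=B_{2m}$, and write $\cC_x$ for the component of $x$ in $X\cap\Lambda$. Let $\cN(X)$ be the number of components of $X\cap\Lambda$ meeting $\Sigma=\{x:|x|=2m\}$, plus the number of closed sites of $\Sigma$. This is a decreasing function of $X$, and $0\le\cN\le Cm^{d-1}$.

Fix a level in $[\alpha,\alpha']$ and $z\in B_m$. The translate of $\Two(s,m)$ by $z$ implies, for some $x,y\in B(z,s)$, the event $\cA_{xy}$ that $\cC_x$ and $\cC_y$ are different and both meet $\Sigma$.

Condition on values $V_1,V_2$ of $\cC_x,\cC_y$ for which $\cA_{xy}$ occurs. Let $X'$ be as in~\eqref{eq:fresh} for $V=V_1\cup V_2$. By Lemma~\ref{lem:two}, with probability at least $s^{-C_1}$ some path in $B(z,3s)$ from $x$ to $y$ lies in $X'\cup B(x,n)\cup B(y,n)$. Let $w_1$ be its last site in $V_1^{+n}$, and let $w_2$ be its first site in $V_2^{+n}$ from $w_1$ on. The sites strictly between them lie outside $V^{+n}$, and so belong to $X$. Consequently, for some $w\in B(z,3s)$, the following event occurs:
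\[
\cA_{xyw}=\cA_{xy}\cap\left\{\begin{minipage}{0.64\linewidth}
$\cC_w$ has diameter at least $n$, and for some $w_1,w_2\in B(z,3s)$, both $\cC_x$ and $\cC_w$ meet $B(w_1,3n)$, and both $\cC_w$ and $\cC_y$ meet $B(w_2,3n)$
\end{minipage}\right\}.
\]
Indeed, if $|w_1-w_2|\le2n$ we take $w=x$ and replace $w_2$ by $w_1$. Otherwise we take for $w$ a site of the path between $w_1$ and $w_2$. Thus $\PP[\cA_{xy}]\le s^{C_1}\sum_w\PP[\cA_{xyw}]$.

On $\cG$, condition $\bP$ on values of $\cC_x,\cC_y,\cC_w$ for which $\cA_{xyw}$ occurs. We apply Lemma~\ref{lem:surgery} with $W=\emptyset$ and $D=B(z,4s)$. By Proposition~\ref{prop:bridge} and the Harris inequality, $q\ge K^{-2}$. If opening a set $U\subseteq D$ joins $\cC_x$ to $\cC_y$, then $\cN$ decreases by at least one. So~\eqref{eq:surg1} and~\eqref{eq:russo} give
\[
\bP[\cA_{xyw}]\le CK^2s^{9d}\sum_{u\in B(z,4s)}I_u(-\cN).
\]
We sum over $x,y,w$ and over $z\in B_m$, take expectations, and recall that $K\leq s$. This yields
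\[
m^d\,\PP[\Two(s,m)]\le Cs^{C_1+13d+2}\,\frac d{d\beta}\EE[\cN(X_\beta)]+\err .
\]
Integrating over $\beta\in[\alpha,\alpha']$ proves the claim with $C_2=C_1+13d+3$.
\end{proof}

We now fix
\begin{equation}\label{eq:kappa}
\kappa=1/(4C_2).
\end{equation}

\subsection{A dense cluster}

We write $\ell_L$, $n_L$ and $X^L_\alpha$ for the objects in~\eqref{eq:scales} with $R$ replaced by $L$.

\begin{prop}\label{prop:dense}
Let $\alpha<\alpha_c$. With probability $1-O(L^{-\infty})$, some component of $X^L_\alpha\cap B_{3L}$ meets $B(z,n_L)$ for every $z\in B_{2L}$.
\end{prop}

\begin{proof}
Let $R=\lceil(\log L)^{5/\kappa}\rceil$, and let $\ell$, $K$, $X$ refer to this $R$. Choose $\eps>0$ with $\alpha+5\eps<\alpha_c$, and take $r,x,s$ from Proposition~\ref{prop:steer} at level $\alpha+5\eps$. Note that $s\ge R^{\kappa^2}$ and $r\ge\ell_L$. By symmetry we may assume that $x_1=|x|$, and we call this number $j$.

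We pass to $\varphi$ by~\eqref{eq:close}, apply Proposition~\ref{prop:thr}, and return to $\varphi^\ell$. Each step lowers the level by $\eps$. Since $\log K=o(\sqrt{\log R})$, we obtain
\begin{equation}\label{eq:likely}
\PP[B_{3s}\not\lr B(x,3s)\inn X_{\alpha+2\eps}\cap B_{5r}]\le\exp\{-c\sqrt{\log R}\}.
\end{equation}
Let $m=\lfloor j/6\rfloor$, so that $m\ge r/(7K^{20})$. By Proposition~\ref{prop:twoarm} and~\eqref{eq:kappa}, there is $\beta\in[\alpha+\eps,\alpha+2\eps]$ at which
\begin{equation}\label{eq:unique}
\PP[\Two(3s,m)]\le r^{-1/2}.
\end{equation}

Let $x^{(i)}$ be obtained from $x$ by exchanging the coordinates $1$ and $i$. Call $v\in2j\Z^d$ \emph{good} if $|\varphi^\ell-\varphi^{\ell_L}|\le\eps$ on $B(v,15r)$ and, for each $i$:
\begin{itemize}
\item $B(v+x^{(i)},3s)$ is joined in $X_\beta\cap B(v,15r)$ to $B(v,3s)$, and also to $B(v+2je_i,3s)$;
\item at level $\beta$, none of the translates of $\Two(3s,m)$ by $v$, $v+x^{(i)}$, $v+2je_i$ occurs.
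\end{itemize}
By~\eqref{eq:trunc}, \eqref{eq:likely}, \eqref{eq:unique} and symmetry, $v$ is good with probability at least $1-C\exp\{-c\sqrt{\log R}\}$. This event depends only on the $\xi_z$ with $z\in B(v,16r)$. If $v$ is good, exactly one component of $X_\beta\cap B(v,3m)$ joins $B(v,3s)$ to distance $3m$ from $v$. If $v$ and $v+2je_i$ are both good, their components are connected in $X_\beta\cap B(v,15r)$, which is a subset of $X^L_\alpha$.

Group the points of $2j\Z^d$ into cubic blocks with $\lceil r/j\rceil$ points per side, and call a block good if all its points are good. The good blocks form a site percolation whose range of dependence is bounded uniformly in $L$. A block fails to be good with probability at most $CK^{20d}\exp\{-c\sqrt{\log R}\}$, which tends to $0$. By~\cite{LSS}, for large $L$ the good blocks dominate a Bernoulli site percolation with any prescribed density below $1$.

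For Bernoulli percolation with density close to $1$ in a cube of side $N$, some cluster of the cube meets all its sub-cubes of side $k$, except with probability $CN^de^{-ck}$. This is a standard Peierls estimate, see~\cite{PP}. We apply it to the blocks meeting $B_{2L}$, with $k=\lceil\log^2L\rceil$. As $r\log^2L=o(n_L)$, the claim follows.
\end{proof}

\subsection{The main results}

\begin{theorem}\label{thm:sharp}
Assume~\eqref{eq:H}. Then $\overline\alpha=\alpha_*=\alpha_{**}=\alpha_c$. Moreover, for $\beta_-<\beta_+<\alpha_*$,
\begin{equation}\label{eq:bad}
\PP[\Bad_L(\beta_+,\beta_-)]=O(L^{-\infty}).
\end{equation}
\end{theorem}

\begin{proof}
We first prove~\eqref{eq:bad} for $\beta_-<\beta_+<\alpha_c$. We use~\eqref{eq:scales} with $R=L$, and $\Lambda=B_{3L}$. Choose $\eps>0$ such that $\alpha_0=\beta_++\eps<\alpha_c$ and $\beta=\beta_-+\eps<\alpha=\beta_+-\eps$. Call a component of $X_\alpha\cap\Lambda$ \emph{dense} if it meets $B(z,n)$ for all $z\in B_{2L}$. Call it \emph{large} if it contains a connected subset of $B_{2L}$ of diameter at least $L/10$.

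Fix $x,y\in\Lambda$. On $\cG$, condition $\bP$ on their components $V_1\ne V_2$ in $X_\alpha\cap\Lambda$, and suppose that $V_1$ is large and $V_2$ is dense. There are at least $cL/n$ points $z\in V_1\cap B_{2L}$ whose boxes $B(z,7n)$ are disjoint, and $V_2$ meets each $B(z,n)$. By Proposition~\ref{prop:bridge} and~\eqref{eq:surg2}, in each of these boxes, independently, $X_\beta$ joins $V_1$ to $V_2$ with probability at least $c/K$. So $V_1$ and $V_2$ remain disconnected in $X_\beta\cap\Lambda$ with probability at most $\exp\{-cL/(nK)\}$.

By a union bound over $x,y$, by~\eqref{eq:close} and by Proposition~\ref{prop:dense}, the following three facts hold with probability $1-O(L^{-\infty})$:
\begin{itemize}
\item every large component is joined in $X_\beta\cap\Lambda$ to every dense component;
\item $|\varphi-\varphi^\ell|\le\eps$ on $\Lambda$;
\item some component of $X_{\alpha_0}\cap\Lambda$ meets all $B(z,n)$, $z\in B_{2L}$.
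\end{itemize}
The last component lies in $E^{\ge\beta_+}$ and runs from near the center of $[0,L)^d$ to the outside of this cube. This excludes the first alternative in $\Bad_L$. It is also contained in a dense component. The two components in the second alternative are contained in large components. They are therefore connected in $X_\beta\cap\Lambda\subseteq E^{\ge\beta_-}\cap[-3L,4L)^d$. This proves~\eqref{eq:bad} below $\alpha_c$.

By stationarity, for each $k$ the sum over $L$ and over $x\in B_{L^d}$ of $L^k$ times the $\PP^\omega$-probability of the translate of $\Bad_L(\beta_+,\beta_-)$ by $x$ has finite expectation. So it is $P$-a.s.\ finite, simultaneously for all $k\in\mathbb N$ and all rational $\beta_-<\beta_+<\alpha_c$. Each alternative in $\Bad_L$ is monotone in the levels, so this extends to real levels. Thus $\overline\alpha\ge\alpha_c$. In the same way, Lemma~\ref{lem:sub} gives $\alpha_{**}\le\alpha_c$. We conclude by~\eqref{eq:order}.
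\end{proof}

\begin{theorem}\label{thm:disc}
Assume~\eqref{eq:H}. Let $\alpha<\alpha_*$, and let $A\subseteq(-M,M)^d$ be compact with non-empty interior and $\capa(A)=\capa(\mathring A)$. Let $\eta\in C_c(\R^d)$ and $\Delta>0$. Then, for $P$-a.e.\ $\omega$, \eqref{eq:rate} holds and, in the notation~\eqref{eq:dev},
\[
\limsup_{N\to\infty}\frac1{N^{d-2}}\log\PP^\omega\big[\mathcal F_N(\alpha_*-\alpha)\,\big|\,\cD^\alpha_N\big]<0 .
\]
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:sharp}, the right-hand sides of~\eqref{eq:CNlow} and~\eqref{eq:CNup} agree, which gives~\eqref{eq:rate}. The second claim follows by dividing the bound of~\cite[Theorem 7.2]{CN}, recalled above~\eqref{eq:dev}, by $\PP^\omega[\cD^\alpha_N]$.
\end{proof}

\section{An ergodic environment without a disconnection rate}\label{sec:counter}

In this section we show that Theorems~\ref{thm:sharp} and~\ref{thm:disc} do not extend to all ergodic environments. Let $h_*>0$ be the threshold for $\omega\equiv1$. By scaling, the threshold for $\omega\equiv\lambda$ is $h_*/\sqrt\lambda$. Lemma~\ref{lem:sub} and Theorem~\ref{thm:sharp} apply to both of these constant environments.

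\begin{theorem}\label{thm:counter}
There is a law $P$ on $\{\lambda,1\}^{\EE_d}$ which is a factor of i.i.d.\ variables, hence mixing, and is invariant under all lattice symmetries, with the following property. For $h_*<\alpha<h_*/\sqrt\lambda$ and every compact $A\subseteq(-M,M)^d$ with non-empty interior, \eqref{eq:osc} holds for $P$-a.e.\ $\omega$. Moreover,
\[
\overline\alpha\le h_*<h_*/\sqrt\lambda\le\alpha_{**}.
\]
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1: The environment.} Let $w_1=10$, $w_{k+1}=w_k^{10d}$ and $N_k=w_k^{2(d-1)}$. Define a finite grid of thin walls by
\[
H_k=\{x\in B_{N_k^2}:\ \mathrm{dist}(x_i,w_k^2\Z)\le w_k\text{ for some }i\}.
\]
Let $\Pi_k$, $k\ge1$, be independent Bernoulli subsets of $\Z^d$ of density $N_k^{-2d}$. We call $\Pi_k+H_k$ the $k$-th layer. It meets $B_{w_k}$ with probability at most $C/w_k$. So almost surely $B_{w_k}$ misses the $k$-th layer for all large $k$, and each edge meets finitely many layers. Set $\omega_e=\lambda$ if $e$ meets some layer and the largest index of such a layer is odd. Set $\omega_e=1$ otherwise. This is a factor of i.i.d.\ variables with all lattice symmetries.

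The events $\{\Pi_k\cap B_{N_k^2/4}\ne\emptyset\}$ are independent and have probability at least $c$. Also $N_k^2\le w_{k+1}$. So for $P$-a.e.\ $\omega$ there are infinitely many even $k$, and infinitely many odd $k$, for which $\Pi_k$ has a point $u\in B_{N_k^2/4}$ and no higher layer meets $B_{N_k^2}$. Fix such $\omega$, a large such $k$, and $u$. Write $N=N_k$, $w=w_k$ and $L=\lfloor w/10\rfloor$. Let $b=1$ if $k$ is even and $b=\lambda$ if $k$ is odd.

Call $x\in B_{2MN}$ a \emph{wall point} if $x_i-u_i\in w^2\Z$ for some $i$. All edges meeting $B(x,w)$ then have conductance $b$. By the domain Markov property, the field in $B(x,w)$ is the sum of a Dirichlet free field with conductance $b$ and an independent harmonic field. By~\eqref{eq:green}, the latter has variance at most $Cw^{2-d}$ on $B(x,w/2)$. The same decomposition holds in the constant environment $b$. Hence, for fixed $\eps>0$, the fields in the environments $\omega$ and $b$ can be coupled so that they differ by at most $\eps$ on $B(x,w/2)$, except with probability $O(N^{-\infty})$.
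\smallskip

\noindent\textbf{Step 2: Even $k$.} A path from $A_N$ to $S_N$ has diameter at least $cN\gg w^2$. So it visits a wall point $x\in B_{MN}$ and crosses from $B(x,L)$ to $\partial B(x,2L)$. Choose $\eps<\alpha-h_*$. By the coupling and Lemma~\ref{lem:sub}, such a crossing in $E^{\ge\alpha}$ has $\PP^\omega$-probability $O(N^{-\infty})$. A union bound over $x$ shows that $\PP^\omega[\cD^\alpha_N]\to1$ along these $k$.
\smallskip

\noindent\textbf{Step 3: Odd $k$.} Choose $\eps>0$ with $\alpha+5\eps<h_*/\sqrt\lambda$. By the coupling and~\eqref{eq:bad}, the translate of $\Bad_L(\alpha+4\eps,\alpha+\eps)$ by a wall point has $\PP^\omega$-probability $O(N^{-\infty})$.

The set $A_N$ contains a box of side $cN$. Consider the lines in direction $e_1$ through the middle half of this box whose other coordinates agree with those of $u$ modulo $w^2$. Their number $m$ is at least $c(N/w^2)^{d-1}=cN^{d-2}$. Along each line, place a chain of adjacent cubes of side $L$ from $A_N$ to beyond $S_N$, with corners on the line. These corners are wall points. So the following event $\cA$ has $\PP^\omega$-probability at least $\frac12$: within distance $w$ of each of the $m$ lines, there is a path in $E^{\ge\alpha+\eps}$ from $A_N$ to $S_N$.

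Suppose that $\varphi\in\cA$ and $\varphi+h\in\cD^\alpha_N$, with $h$ in the Cameron--Martin space. Then each of the $m$ paths contains a point $x_i$ with $h(x_i)<-\eps$. By Cauchy--Schwarz and~\eqref{eq:green},
\[
\eps^2m^2\le\cE^\omega(h)\sum_{i,i'}g^\omega(x_i,x_{i'})\le Cm\,\cE^\omega(h)\Big(1+\sum_{\substack{v\in\Z^{d-1}\\0<|v|\le CN/w^2}}(w^2|v|)^{2-d}\Big).
\]
The last sum is at most $CNw^{-2(d-1)}=C$. Hence $\cE^\omega(h)\ge c\eps^2N^{d-2}$. Gaussian isoperimetry gives $\PP^\omega[\cD^\alpha_N]\le\exp\{-c\eps^2N^{d-2}\}$, with $c$ depending on $A$ and $M$ but not on $k$. This proves~\eqref{eq:osc}.
\smallskip

\noindent\textbf{Step 4: The critical levels.} By~\eqref{eq:CNup}, the first part of~\eqref{eq:osc} is impossible if $\alpha<\overline\alpha$. The event $\cD^\alpha_N$ increases with $\alpha$, so by~\eqref{eq:CNlow} the second part is impossible if $\alpha\ge\alpha_{**}$. Thus $\overline\alpha\le\alpha<\alpha_{**}$ for every $\alpha\in(h_*,h_*/\sqrt\lambda)$.
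\end{proof}

\end{document}
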